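\documentclass[aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\bf P}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{On the displacement of a particle surviving among mobile traps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give rigorous results for the motion of a surviving $A$ particle in the lattice
reaction $A+B\to B$, with both species diffusing and with any concentration of $B$.
Its mean squared displacement is of order $\sqrt t$ in $d=3$, $t/\ln t$ in $d=4$,
and $t$ in $d\ge5$, with matching upper and lower bounds. In $d=2$ the whole
trajectory stays within a power of $\ln t$, and in $d=1$ its span is $t^{1/3+o(1)}$.
Thus the upper critical dimension for the displacement is four, and the non-monotonic
dependence on $d$ seen by Mehra and Grassberger (Phys. Rev. E {\bf 65}, 050101
(2002)) persists at arbitrarily late times. For $d\ge3$ we also find the exact order
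of the leading correction to the Bramson-Lebowitz decay law.
\end{abstract}

\maketitle

A particle which has escaped absorption for a long time need not move like a free
one. The classic example is diffusion among static traps, which goes back to
Smoluchowski \cite{smoluch}. There the survival probability is a stretched
exponential \cite{dv}, and the survivors are those which stay in a large empty
region \cite{sznitman}.

Much less is known for the reaction $A+B\to B$ when the traps $B$ also diffuse.
Bramson and Lebowitz \cite{bl} showed that the survival probability of an $A$
decays as
\begin{equation}
 -\ln P_A(t)\asymp\left\{\begin{array}{ll}
   \sqrt t\qquad & d=1\\ t/\ln t\qquad & d=2\\ t & d\ge3,\end{array}\right.
 \label{BL}
\end{equation}
where $\asymp$ means that the ratio lies between two positive constants. The
amplitudes for $d\le2$ were found by Bray and Blythe \cite{bb} and justified in
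\cite{bmb,mobc,dgrs}. Mehra and Grassberger \cite{mg} simulated the model and found
large corrections to Eq.(\ref{BL}). They also measured the mean squared displacement
$\av{R_A^2}$ of the survivors. Guided by Eq.(\ref{BL}), they expected
$\av{R_A^2}\sim t$ in $d=3$, and the same up to logarithms in $d=2$. Their data
grew much more slowly and were not even monotonic in $d$, which they took as a sign
that the times were too short.

Later work on the displacement dealt mostly with $d=1$. An expansion for slow $A$
particles \cite{abb} predicts $t^{1/4}$ for the end point and $t^{1/3}$ for the
middle of the trajectory. Athreya, Drewitz and Sun \cite{ads1} proved for continuous
time walks that the span lies between const\,$t^{1/3}$ and $t^{11/24+\epsilon}$, and
conjectured that $1/3$ is the true exponent. For Brownian particles \"Oz \cite{oz}
lowered the upper exponent to $5/11$. For $d\ge6$ an invariance principle was proven
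in \cite{ads2}, with a diffusion constant which was shown to be positive for weak
absorption. It was conjectured there that the motion is diffusive for all $d\ge3$
and all absorption rates. We know of no theorem on the displacement for
$2\le d\le5$.

Here we treat all dimensions, for the discrete time model simulated in \cite{mg}. The
initial numbers of $B$s on the sites of $\mathbb Z^d$ are independent Poisson
variables with mean $c>0$. One $A$ starts at the origin. In each time step every
particle jumps independently to a random neighbour, and the $A$ is absorbed as soon
as it shares a site with a $B$. Its path is $X=(X_0,\dots,X_t)$. We write $\PP$ and
$\av{\cdot}$ for probabilities and averages {\it conditioned on survival up to time}
$t$, and
\[
  V(u,s)=\av{(X_s-X_u)^2},\qquad \av{R_A^2}=V(0,t).
\]
Distances $|\cdot|$ are taken in the maximum norm. The diameter of the path during a
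time interval $I$ is $D(I)$, and $D_t=D([0,t])$ is the span. The letters $C$ and
$\delta$ denote large and small positive constants, which may depend on $d$ and $c$
and may change from line to line.

We shall prove the following, for every $c>0$. In low dimensions, for every
$\epsilon>0$ and all sufficiently large $t$,
\begin{align}
 d=1:&\qquad \PP(\delta t^{1/3}\le D_t\le t^{1/3+\epsilon})=1-o(1),
   &\delta\sqrt t&\le\av{R_A^2}\le t^{2/3+\epsilon},\label{res1}\\
 d=2:&\qquad \PP(D_t\le(\ln t)^C)=1-o(1),
   &\delta\ln t&\le\av{R_A^2}\le(\ln t)^C.\label{res2}
\end{align}
For $d\ge3$ let $G_d(n)=\sum_{r=1}^n r^{1-d/2}$. Then, uniformly in
$0\le u<u+n\le t$,
\begin{equation}
 V(u,u+n)\asymp\frac{n}{G_d(n)}\asymp\left\{\begin{array}{ll}
   \sqrt n\qquad & d=3\\ n/\ln(n+1)\qquad & d=4\\ n & d\ge5,\end{array}\right.
 \label{res3}
\end{equation}
and there is a constant $\lambda_d>0$ such that
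\begin{equation}
  -\ln P_A(t)-\lambda_d t\asymp G_d(t). \label{res4}
\end{equation}

The mechanism is that a trap which hits the path twice can kill the particle only
once. Two parts of the path separated by a time $n$ therefore attract each other,
with a spring constant of order $n^{-1-d/2}$ when $d\ge3$. Eq.(\ref{res3}) is what
one expects for a harmonic chain with such springs, and similar laws are known for
integer valued long range chains \cite{garban,cdl}. Our interaction is neither
harmonic nor a sum of pair terms, so these results cannot be applied.

\medskip
The proof has four ingredients. The first is an exact mapping onto a
{\it ferromagnetic Ising model}. Embedding Ising spins by means of reflections is the
idea behind Wolff's cluster algorithm \cite{wolff}, and it has been used for proofs
about random surfaces, see \cite{cp}.

Let $\nu$ be the sum, over all starting sites, of the laws of a random walk $Y$. The
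trap paths form a Poisson process with intensity $c\nu$. Thus $\PP$ gives each
nearest neighbour path a weight proportional to $e^{-c\mu(X)}$, where
\[
  \mu(X)=\nu(Y_s=X_s\hbox{ for some }0\le s\le t).
\]
This weight is invariant under translations and reflections. Fix a time $\tau$ and a
lattice plane $H$, perpendicular to an axis, in a prescribed position relative to
$X_\tau$. Use coordinates in which $H=\{x_1=0\}$. The {\it folded} path $\bar X$ is
obtained by replacing the first coordinate of $X_u$ by its modulus $h_u$, the height.
The sign of this coordinate is $\sigma_u$, with $\sigma_u=0$ on $H$. An excursion is a
maximal time interval on which $h_u>0$. Given $\bar X$, the path is specified by one
spin $\pm1$ per excursion. We shall only need observables which are even under a
global flip, so all spins can be regarded as free.

Fold the traps in the same way. Under $\nu$ and given $\bar Y$, their excursions have
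independent fair signs. Call $s\in[0,t]$ a {\it contact} if $\bar Y_s=\bar X_s$, and
let $k$ be the number of contacts. For an excursion $e$ of the trap let $S_e$ be the
set of excursions of $X$ with which it has contacts, and put $m=\sum_e|S_e|$. Let
$W(\sigma)$ be the probability, given $\bar Y$, that the trap misses the particle. It
vanishes if there is a contact on $H$. Otherwise
\begin{equation}
 W(\sigma)=\prod_{e:\,S_e\ne\emptyset}\tfrac12\,
   {\bf 1}\{\sigma\hbox{ is constant on }S_e\}
 =2^{-m}\prod_e\ \sum_{S\subset S_e,\ |S|\,{\rm even}}\ \prod_{E\in S}\sigma_E .
 \label{W}
\end{equation}
Since $\mu=\nu(k\ge1)-\int_{k\ge1}W\,d\nu$, the spins have, given $\bar X$, the
Boltzmann weight $e^{F(\sigma)}$ with $F=c\int_{k\ge1}W\,d\nu$.

Call a function of the spins {\it ferromagnetic} if it is a polynomial with
nonnegative coefficients. Sums, products and exponentials of such functions are
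ferromagnetic, and their sums over all configurations are nonnegative
\cite{griffiths}. By Eq.(\ref{W}), $F$ is ferromagnetic. We also need its pair
couplings. Let ${\cal C}_{us}$ be the set of trap paths which have no contact on $H$,
and for which $u$ and $s$ are contacts in the same trap excursion. For these
$W\sigma_u\sigma_s=W$. The coefficient of $\sigma_u\sigma_s$ in $W$ thus equals the
constant term, which is at least $2^{-m}$. There are at most $k^2$ such pairs. Hence
$F-\sum_{u<s}J_{us}\sigma_u\sigma_s$ is still ferromagnetic, where
\begin{equation}
  J_{us}=c\int_{{\cal C}_{us}}2^{-m}k^{-2}\,d\nu . \label{J}
\end{equation}

This has three consequences. First, let $y=\sum_{u<s}J'_{us}\sigma_u\sigma_s$, where
$0\le J'_{us}\le J_{us}$ depends only on $\bar X$. Then $e^F-e^{F-y}=e^{F-y}(e^y-1)$
is ferromagnetic, so that
\begin{equation}
  \av{e^{-y}}\le1. \label{dia}
\end{equation}

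Second, $\av{\sigma_u\sigma_s\,|\,\bar X}\ge0$. Taking $H$ through $X_\tau$ and
summing over the axes gives
\begin{equation}
  V(u,\tau)+V(\tau,s)-V(u,s)=2\av{(X_u-X_\tau)\cdot(X_s-X_\tau)}\ge0. \label{tri}
\end{equation}
In particular $V(u,s)\le s-u$, which is the upper bound in Eq.(\ref{res3}) for
$d\ge5$. For any coordinate $Z$ of $X$ we get in the same way
$\av{\sinh\zeta(Z_{s-1}-Z_u)\,\sinh\zeta(Z_s-Z_{s-1})}\le0$. By induction
$\av{\cosh\zeta(Z_s-Z_u)}\le(\cosh\zeta)^{s-u}$, and so
\begin{equation}
 \PP(|X_s-X_u|\ge x)\le2d\,e^{-x^2/2(s-u)},\qquad
 \PP(D(I)\ge x)\le Ce^{-x^2/CL} \label{gauss}
\end{equation}
for an interval $I$ of length $L$. The second bound follows from the first by
bisecting $I$ repeatedly and allowing increments $\delta x2^{-j/4}$ at level $j$.

Third, folding makes a set of positions more likely. Put the origin at $X_\tau$. Let
$\phi$ be the map which fixes the origin's side of a plane $x_j=a\ne0$ and reflects
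the other side onto it. Let $Q$ be a box centred at the origin, and let $Q'$ be $Q$
lengthened by $2|a|$ at both ends in direction $j$. Then for any times $t_i$ and
sites $z_i$
\begin{equation}
 \PP(X_{t_i}=z_i\ \forall i;\ X\subset Q)\le
 \PP(X_{t_i}=\phi z_i\ \forall i;\ X\subset Q'). \label{fold}
\end{equation}
Indeed, between $Q$ and $Q'$ lies a box symmetric about the plane, and staying in it
is a property of $\bar X$. Given $\bar X$, a sign pattern $(s_i)$ at the times $\tau$
and $t_i$ (omitting those spent on the plane) has probability
$\av{\prod_i(1+s_i\sigma_i)/2\,|\,\bar X}$. All spin correlations are nonnegative, so
this is largest when all $s_i$ agree.

\medskip
The second ingredient is a lower bound on $J_{us}$. Put $\Lambda=\ln t$. For $d\le2$
and an integer $R$ with $\Lambda^5\le R\le\Lambda\sqrt t$, call a path
{\it $R$-regular} if its span is at most $R$ and
\begin{equation}
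  |X_s-X_u|\le\Lambda^{3/4}|s-u|^{1/2}\quad\hbox{for all }u,s. \label{mod}
\end{equation}
If $X$ is $R$-regular, so is $\bar X$. Let $K$ be a constant, to be fixed below, and
let $I$ be an interval of sufficiently large length $L$. Call $\bar X$ {\it good} if
during $I$ it visits $H$ and has diameter at most $K\sqrt L$, and, for $d\le2$, if it
is also $R$-regular. We claim that for good paths
\begin{equation}
 J_{us}\ge\gamma\,h_uh_s\,L^{-1-d/2}\qquad
 \hbox{if } u,s\in I,\quad s-u\ge L/4,\quad h_u,h_s\ge h_*, \label{coup}
\end{equation}
with
\[
 (h_*,\gamma)=\left\{\begin{array}{ll}
  (R\Lambda^{-3},\ t^{-1-\epsilon})\qquad & d=1\\
  (R\Lambda^{-3},\ \Lambda^{-C}) & d=2\\
  (C,\ \delta) & d\ge3.\end{array}\right.
\]
Here $\epsilon>0$ is arbitrary, and $t$ is large if $d\le2$. We prove
Eq.(\ref{coup}) when we come to the individual dimensions. It is then convenient to
let the traps walk for all positive and negative times, while counting contacts only
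in $[0,t]$.

We shall use standard facts on the free walk \cite{ll}. Its propagator satisfies
$p_n(z)\le Cn^{-d/2}e^{-|z|^2/Cn}$. Also $p_n(z)\ge\delta n^{-d/2}$ for large $n$, if
$|z|=O(\sqrt n)$ and $z$ has the right parity. Since the steps are exchangeable,
\begin{equation}
  p_n(z-e_1)-p_n(z+e_1)=\frac{2d\,z_1}{n+1}\,p_{n+1}(z). \label{grad}
\end{equation}
Let $q_n(x,x')$ be the propagator for walks which stay at positive height. By the
method of images it is the sum of Eq.(\ref{grad}) over
$z_1=|x_1-x_1'|+1,\dots,x_1+x_1'-1$ in steps of two, the other components of $z$
being those of $x'-x$. These $z_1$ add up to $x_1x_1'$. Therefore
\begin{equation}
 q_n(x,x')\le Cn^{-d/2}\min\Big(1,\frac{x_1x_1'}{n}\Big)e^{-|x-x'|^2/Cn},\qquad
 q_n(x,x')\ge\delta\,x_1x_1'\,n^{-1-d/2}. \label{q}
\end{equation}
The lower bound requires large $n$, the right parity, and
$x_1,x_1',|x-x'|=O(\sqrt n)$. In this case we call the walk conditioned to go from $x$
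to $x'$ at positive height a {\it bridge}. For $1\le r\le n/2$ the bridge is at $z$
after $r$ steps with probability
\begin{equation}
 \frac{q_r(x,z)\,q_{n-r}(z,x')}{q_n(x,x')}\le C\,\frac{z_1}{x_1}\,q_r(x,z)
 \le Cr^{-d/2}\min\Big(1,\frac{z_1^2}{r}\Big)e^{-|z-x|^2/Cr}. \label{bridge}
\end{equation}
For the last step note that either $z_1\le2x_1$, or $|z-x|\ge z_1/2$ and the Gaussian
absorbs the factor $z_1^2/r$. The same bound holds from the other end.

\medskip
The third ingredient turns the couplings into a bound on the motion. Let
$I',I''\subset I$ be intervals at distance at least $L/4$, each containing at least
$L/2N$ times. Let $\alpha$ and $\beta$ be the means of
$\sigma_uh_u{\bf 1}\{h_u\ge h_*\}$ over $I'$ and $I''$. By Eq.(\ref{coup}) we may use
Eq.(\ref{dia}) with
\begin{equation}
  y=\kappa\,\alpha\beta\,{\bf 1}\{\bar X\hbox{ is good}\},\qquad
  \kappa=\gamma L^{1-d/2}/4N^2. \label{y}
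\end{equation}
So it is unlikely that the path lies well above $H$ during one interval and well
below it during the other.

For $16\le N\le L$, cut $I$ at $N+1$ grid times (including its ends) into $N$ blocks
whose lengths differ by at most one. Let $D=D(I)$, and let $D^*$ be the largest
diameter of a block. We call $I$ {\it steady} if $D\ge30D^*$.

Some coordinate $Z$ differs by $D$ between two times in $I$. We can link these times
through the end points of $I$ by at most three pairs of times, each at least $L/2$
apart. Thus $|Z_s-Z_u|\ge D/3$ for some $u,s$ with $s-u\ge L/2$. The blocks $I'\ni u$
and $I''\ni s$ are at distance at least $L/4$. If $I$ is steady, there is a grid time
$\tau$ between them with $Z_\tau$ within $D^*$ of $(Z_u+Z_s)/2$. The two blocks then
lie on opposite sides of the plane through $X_\tau$, at heights at least
$D/6-2D^*\ge D/10$. If also $10h_*\le D\le K\sqrt L$, then $y\le-\kappa D^2/100$ for
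one of at most $dN^3$ choices of axis, blocks and $\tau$. Hence for $x\ge10h_*$
\begin{equation}
  \PP(I\hbox{ steady},\ x\le D\le K\sqrt L)\le dN^3e^{-\kappa x^2/100}.
  \label{steady}
\end{equation}
For $d\le2$ it is understood here that the event includes $R$-regularity of $X$.

\medskip
The fourth ingredient removes the restriction $D\le K\sqrt L$. Put
$b=\lceil K_0\sqrt L\,\rceil$. By Eq.(\ref{gauss}),
$\PP(D^*>b/60)\le CNe^{-K_0^2N/C}$. We fix $K_0\ge1$ so large that this is at most
$C2^{-dN}e^{-200N}$ for all $N$, and we set $K=4K_0$. Then $3b\le K\sqrt L$. We claim
that for any $R$
\begin{equation}
 \PP(D>2b,\ D_t\le R)\le Ce^{-200N}
  +2^{dN}\,\PP(I\hbox{ steady},\ b/2\le D\le3b,\ D_t\le8R). \label{tail}
\end{equation}
For $R=t$ the conditions on $D_t$ are void.

To prove this, assume $R>2b$ and put the origin at the position at the start of $I$.
Suppose $D>2b$ and $D^*\le b/60$. Then the sequence of positions at the grid times has
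steps at most $b/60$, and it contains a point with $b/2<|z|\le b$. Fold each coordinate
alternately at $b$ and $-b$ until $[-R,R]$ has been mapped into $[-b,b]$. This takes
at most $R/2b+2$ folds per coordinate. By Eq.(\ref{fold}) it does not decrease the
probability of the sequence, provided the box confining the whole path is enlarged
from radius $R$ to radius $4R$. The composed map is at most two-to-one on intervals
of length $2b$. Thus at most $2^{dN}$ of our sequences have the same image. Every
image lies in $[-b,b]^d$ and contains a point with $|z|>b/2$. A path with such grid
positions either has $D^*>b/60$, or is steady with $b/2\le D\le3b$. This gives
Eq.(\ref{tail}).

\medskip
We now go through the dimensions, beginning with $d=1$. To prove Eq.(\ref{coup}) we
construct trap paths which cross the region occupied by the particle so fast that $m$
is small.

An {\it ascent} from a height $h\ge h_*$ to a height $h'$, $h<h'\le2R$, consists of
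stages. A stage starts at some height $z$, ends on first reaching $\min(2z,h')$, stays
above $z/2$, and takes at most $z^2\Lambda^{-3/4}$ steps. A free walk gains height $z$
in this time with probability at least $\exp(-C\Lambda^{3/4})$, and it stays above
$z/2$ with probability at least $1/2$. Both events are increasing in the steps, so
they are positively correlated \cite{harris}. There are $O(\ln\Lambda)$ stages. An
ascent therefore has probability at least $\exp(-C\Lambda^{3/4}\ln\Lambda)=t^{-o(1)}$,
and it lasts at most $2h'^2\Lambda^{-3/4}\le R^2$ steps. A free walk makes on average
at most $CR$ contacts in $R^2$ steps. By Markov's inequality we can thus also require
at most $Rt^{\epsilon/3}$ contacts, and the probability remains $t^{-o(1)}$. By
Eq.(\ref{mod}), contacts above height $z/2$ with different excursions of $X$ are at
least $z^2\Lambda^{-3/2}/4$ steps apart. So an ascent meets only
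$O(\Lambda^{3/4}\ln\Lambda)$ excursions.

Take a trap with $Y_u=h_u$ and $Y_s=h_s$. Going backward from $u$, and also going
forward from $s$, let it ascend to $2R$ and then stay above $R$ for $t$ steps. Each of
these two pieces has weight at least $t^{-o(1)}R/\sqrt t$. Let
$\hat h\le\min(R,K\sqrt L)$ be the largest height of $\bar X$ in $I$. Going forward
from $u$, and also going backward from $s$, let the trap ascend to $2\hat h$. These two
ascents together take less than $L/8$ steps. Join them by any path which stays above
$\hat h$. By Eq.(\ref{q}) this has weight at least
$\delta\hat h^2L^{-3/2}\ge\delta h_uh_sL^{-3/2}$. The parity is right because $\bar X$
is itself a nearest neighbour path. The resulting trap paths are distinct, they belong
to ${\cal C}_{us}$, and all their contacts occur in the four ascents. Thus
$2^{-m}=t^{-o(1)}$ and $k\le4Rt^{\epsilon/3}$. Inserting this into Eq.(\ref{J}) gives
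Eq.(\ref{coup}).

The next step is the same for $d=1$ and $d=2$. Call a probability {\it negligible} if
it is at most $\exp(-\delta\Lambda^{5/4})$. A sum of polynomially many such terms is
again negligible. We show that
\begin{equation}
  \PP(R/2<D_t\le R)\hbox{ is negligible for integers $R$ with }
  \gamma R^{4-d}\ge\Lambda^{10}. \label{conf}
\end{equation}
By Eq.(\ref{gauss}), Eq.(\ref{mod}) fails with probability at most
$Ct^2\exp(-\Lambda^{3/2}/2)$. We may thus assume that $X$ is $R$-regular. Put
$\ell=\lceil R^2\Lambda^{-2}\rceil$. If $t<64\ell$, Eq.(\ref{mod}) already gives
$D_t<R/2$. So let $t\ge64\ell$, which implies $8R\le\Lambda\sqrt t$.

For each interval of length $L\ge\ell$ apply Eq.(\ref{tail}) with
$N=\lceil\Lambda^{5/4}\rceil$. On its right hand side, failure of Eq.(\ref{mod}) is
negligible even with the factor $2^{dN}$. The rest is bounded by Eq.(\ref{steady})
with $8R$ in place of $R$, since $b/2\ge R/2\Lambda\ge10h_*$ and
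$\kappa b^2\ge\delta\gamma R^{4-d}\Lambda^{-6}\ge\delta\Lambda^4$. Apart from a
negligible event, all these intervals therefore have $D\le K\sqrt L$.

Now take $I',I''\subset I$ as in Eq.(\ref{y}), with $N=32$ and $L\ge\ell$. Suppose that
the means of some coordinate over $I'$ and $I''$ differ by more than $R\Lambda^{-2}$.
For the lattice plane nearest to their midpoint, $\bar X$ is good and
$y\le-\kappa R^2\Lambda^{-4}/9\le-\delta\Lambda^5$. There are only polynomially many
choices of intervals and planes, so by Eq.(\ref{dia}) this is negligible too. We may
thus assume that all such pairs of means agree within $R\Lambda^{-2}$.

For $u\le t/2$ consider those intervals $I_i=[u+4^i\ell,\,u+2\cdot4^i\ell]$, $i\ge0$,
which lie in $[u,u+t/8]$. By Eq.(\ref{mod}), $X_u$ is within $2R\Lambda^{-1/4}$ of the
mean over $I_0$. Consecutive $I_i$ form a pair of the above kind. So does the last
$I_i$ together with $[7t/8,t]$, taking $I=[0,t]$. Times $u>t/2$ are linked in the same
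way to $[0,t/8]$, which in turn forms a pair with $[7t/8,t]$. Hence
$D_t\le4R\Lambda^{-1/4}+C\Lambda\cdot R\Lambda^{-2}<R/2$, and Eq.(\ref{conf}) follows.
Summing it over $R\le t$ gives both upper bounds in Eq.(\ref{res1}), since $\epsilon$
is arbitrary and $D_t\le t$.

The lower bound on the span is the counterpart of that in \cite{ads1}, and is short in
our model. In any dimension $\mu(X)$ is the mean number of distinct sites visited by
$Y-X$, for a walk $Y$ started at $0$. In $d=1$ this is one plus half the mean span of
$Y-X$. The span is a seminorm, and $Y$ has the same law as $-Y$. Hence
$\mu_0\le\mu(X)\le\mu_0+D_t/2$, where $\mu_0$ is one plus half the mean span of $Y$. A
free walk has span at most $r$ with probability between $e^{-Ct/r^2}$ and
$e^{-\delta t/r^2}$, for $1\ll r\ll\sqrt t$. Comparing $r=\eta t^{1/3}$ with
$r=t^{1/3}$ gives $\PP(D_t\le\eta t^{1/3})\le\exp[(C-\delta\eta^{-2})t^{1/3}]$, which
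tends to zero for small $\eta$.

For the lower bounds on $\av{R_A^2}$ in $d=1$ and $2$, note that without absorption
the traps seen from the particle form a reversible Markov chain. Thus $P_A(s+s')$ is
the Poisson average of $v_sv_{s'}$, where $v_s$ is the chance to survive $s$ steps from
a given configuration. By the Schwarz inequality, $-\ln P_A$ is concave on even times.
It is also nonnegative and increasing, so
\[
  \ln\frac{P_A(t-n)}{P_A(t)}\le\frac{n+2}{t}\,|\ln P_A(t+1)| .
\]
By Jensen's inequality $|\ln P_A(t)|$ is at most $c$ times the mean number of sites
visited by a free walk in $2t$ steps. This is $O(\sqrt t)$ in $d=1$ and $O(t/\ln t)$ in
$d=2$ \cite{de}. Hence $P_A(t)/P_A(t-n)\ge0.9$ for $n=\lfloor\delta\sqrt t\rfloor$ and
$n=\lfloor\delta\ln t\rfloor$, respectively. If we condition only on survival up to
$t-n$, the last $n$ steps are free, and $|X_t|\ge\delta\sqrt n$ with probability at
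least $1/2$. Under $\PP$ this event still has probability at least $0.4$. This
completes the proof of Eq.(\ref{res1}), and gives the lower bound in Eq.(\ref{res2}).

\medskip
For $d=2$ it only remains to prove Eq.(\ref{coup}), since Eq.(\ref{conf}) then gives
the upper bounds in Eq.(\ref{res2}). A good path and its mirror image lie in a square
$Q$ of radius $R$ centred on $H$. Let the trap go from $\bar X_u$ to $\bar X_s$ at
positive height. By Eq.(\ref{q}) this has weight at least $\delta h_uh_sL^{-2}$. Going
forward from $s$, let it stay at positive height for $R^2$ steps and end in
$Q+10Re_1$. By Eq.(\ref{q}) the probability is at least
$\delta h_s/R\ge\delta\Lambda^{-3}$. Then let it avoid $Q$ for $t$ further steps. This
has probability at least $\delta/\Lambda$, by the logarithmic law for the exit from an
annulus \cite{ll}. Do the same going backward from $u$.

These paths belong to ${\cal C}_{us}$. Given the end points in $Q+10Re_1$, all their
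contacts occur on three bridges, which are part of a single trap excursion. We use
Eq.(\ref{bridge}) with $z_1\le R$. The far halves of the two outer bridges contribute
$O(1)$ contacts on average, because of the Gaussian factor. Elsewhere, a time at
distance $r$ from $\{u,s\}$ is a contact with probability at most
$Cr^{-1}\min(1,R^2/r)$. So the mean of $k$ is $O(\Lambda)$. By Eq.(\ref{mod}), contacts
with $r<h_*^2\Lambda^{-3/2}=R^2\Lambda^{-15/2}$ lie in the excursions of $X$ containing
$u$ or $s$. Counting only the other contacts, we see that the mean of $m$ is
$O(\ln\Lambda)$. By Markov's inequality, at least half of the weight has
$2^{-m}k^{-2}\ge\Lambda^{-C}$. This proves Eq.(\ref{coup}), and with it
Eq.(\ref{res2}).

\medskip
For $d\ge3$ the proof of Eq.(\ref{coup}) is simpler. Take again a trap going from
$\bar X_u$ to $\bar X_s$ at positive height, which has weight at least
$\delta h_uh_sL^{-1-d/2}$, and let it walk freely outside $[u,s]$. A time at distance
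$r$ from $\{u,s\}$ is a contact with probability at most $Cr^{-d/2}$. Thus $k$ has
bounded mean. A contact on $H$ requires $r\ge h_*$, and has probability less than $1/4$
if the constant $h_*$ is large. Hence at least half of the weight lies in
${\cal C}_{us}$ and has $m\le k\le C$.

Let now $d=3$, where $\kappa=\delta N^{-2}L^{-1/2}$. Eqs.(\ref{tail}) and
(\ref{steady}) with $N=\lceil L^{1/10}\rceil$ give
$\PP(D>K\sqrt L)\le C\exp(-\delta L^{1/10})$. Next fix $N$ so large that
$30^5N(2/N)^{5/4}\le1/2$. Integrating Eq.(\ref{steady}) for this $N$, and using
$D\le L$ for the remaining tail, we get $\av{D^5;\,I\hbox{ steady}}\le CL^{5/4}$. If
$I$ is not steady, $D^5$ is at most $30^5$ times the sum of the fifth powers of the
block diameters. Let $m_5(L)$ be the supremum of $\av{D(I)^5}$ over all $t$ and all
intervals of length at most $L$. Then
\[
   m_5(L)\le30^5N\,m_5(2L/N)+CL^{5/4},
\]
and $m_5(L)\le CL^{5/4}$ follows by induction. Thus $V(u,u+n)\le C\sqrt n$, the upper
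bound in Eq.(\ref{res3}).

\medskip
In $d=4$ the attraction is marginal, and we must add up its effect over many time
scales. Fix an interval $[u_0,u_0+T]$ with $T$ large. From here on $\Lambda=\ln T$.
Define $V(u,s)$ for all integers $u,s$ by freezing the path outside this interval,
which preserves Eq.(\ref{tri}). Put
\[
  U(r)=\frac1T\sum_{u\in\mathbb Z}V(u,u+r),\qquad
  w(n)=\frac{2}{n(n+1)}\sum_{r=1}^nU(r).
\]
The quantity $w(n)$ is an effective diffusion constant on the time scale $n$, with
$w(1)=1$. Applying Eq.(\ref{tri}) along each of the $r$ grids of spacing $r$ gives
$rV(u_0,u_0+T)\le TU(r)$. Therefore
\begin{equation}
  V(u_0,u_0+T)\le Tw(n)\quad\hbox{for all }n. \label{Vw}
\end{equation}
Direct computation and Eq.(\ref{tri}) also give
\begin{equation}
 w(n-1)-w(n)=\frac{2}{n(n^2-1)}\sum_{r=0}^n\big[U(r)+U(n-r)-U(n)\big]\ge0. \label{dw}
\end{equation}

Take $T^{1/4}\le L\le T^{1/2}$ and write $x=D/\sqrt L$. Let $[\,\cdot\,]_L$ denote
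$1/T$ times the sum of $\av{\cdot}$ over all subintervals $I$ of length $L$. Only $2L$
terms of $U(r)$, $r\le L$, are not covered by such subintervals, so
\begin{equation}
   w(L)\le8[x^2]_L+4T^{-1/2}. \label{wx}
\end{equation}
We first show that steady intervals force $w$ to decrease. Let $y_-=\max(-y,0)$. Since
$e^{-y}\ge1-y+y_-^2/2$, Eq.(\ref{dia}) gives $\av{y_-^2}\le2\av{y}$. Take $y$ from
Eq.(\ref{y}) with $H$ through $X_\tau$. Because $\av{\sigma_u\sigma_s|\bar X}\ge0$ for
every axis, $\av{y}$ is at most $\kappa$ times the mean of
$\av{(X_u-X_\tau)\cdot(X_s-X_\tau)}$ over $u\in I'$, $s\in I''$. Sum this over the
translates of $I$ and divide by $T$. By Eq.(\ref{tri}), a pair $(u,s)$ then contributes
at most $[U(r)+U(n-r)-U(n)]/2$, where $r=\tau-u$ and $L/4\le n=s-u\le L$. Different
pairs give different $(r,n)$. Thus Eq.(\ref{dw}) yields
\[
 [y_-^2]_L\le C\kappa N^2L\,\Delta(L),\qquad \Delta(L)=w(\lfloor L/8\rfloor)-w(L).
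\]
Here $\kappa=\delta/N^2L$. Summing over the $4N^3$ choices made before
Eq.(\ref{steady}), we obtain
\begin{equation}
  [x^4;\ I\hbox{ steady},\ 10h_*\le D\le K\sqrt L]_L\le CN^7\Delta(L). \label{x4}
\end{equation}
Use this first in Eq.(\ref{tail}) with $N=\lceil(\ln\Lambda)/40\rceil$. The result is
$[{\bf 1}\{D>2b\}]_L\le\Lambda^{1/10}\Delta(L)+C\Lambda^{-5}$. Values $x>\ln\Lambda$
are controlled by Eq.(\ref{gauss}), so
\begin{equation}
  [x^3;\ D>2b]_L\le\Lambda^{1/8}\Delta(L)+\Lambda^{-3}. \label{x3}
\end{equation}

Now fix $N$ with $30^3N^{-1/2}\le1/2$, and consider the scales $L_i=N^i$ between
$T^{1/4}$ and $T^{1/2}$. Their number is of order $\Lambda$. Put
\[
 \vartheta=\Lambda^{-1/4},\qquad \varphi(x)=\min(x^4,\vartheta x^3),\qquad
 \varphi_i=[\varphi(x)]_{L_i},\qquad w_i=w(L_i).
\]
If $I$ is not steady, $x$ is at most $30N^{-1/2}$ times the largest value of $x$ for a
block. Since $\varphi(\eta x)\le\eta^3\varphi(x)$ for $\eta\le1$, such intervals
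contribute at most $\varphi_{i-1}/2$ to $\varphi_i$. The others are covered by
Eqs.(\ref{x4}) and (\ref{x3}), apart from a term $O(L_i^{-2})$ due to $D<10h_*$. Thus
\begin{equation}
  \varphi_i\le\tfrac12\varphi_{i-1}+C_1(w_{i-1}-w_i)+C\Lambda^{-3} \label{rec}
\end{equation}
with a constant $C_1\ge1$. By Eq.(\ref{Vw}) we may assume that all $w_i\ge1/\Lambda$,
since otherwise we are done. Splitting at $x=\vartheta$ gives
$[x^2]_{L_i}\le\sqrt{\varphi_i}+\varphi_i/\vartheta^2$. With Eq.(\ref{wx}) this implies
\[
  \varphi_i\ge\delta\min(w_i^2,\vartheta^2w_i)\ge\delta\Lambda^{-2}.
\]
The last term of Eq.(\ref{rec}) is therefore less than $\varphi_{i-1}/6$, and
$\Psi_i=\varphi_i+C_1w_i$ satisfies
\[
  \Psi_{i-1}-\Psi_i\ge\tfrac13\varphi_{i-1}
   \ge\delta\min(\Psi_{i-1}^2,\vartheta^2\Psi_{i-1}).
\]
Initially $\Psi\le C$, by Eq.(\ref{gauss}). After
$O(\vartheta^{-2}\ln\Lambda)=o(\Lambda)$ steps $\Psi\le\vartheta^2$, and from then on
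$1/\Psi$ grows by at least $\delta$ per step. At the last scale
$w_i\le\Psi_i\le C/\Lambda$. By Eq.(\ref{Vw}), this is the upper bound in
Eq.(\ref{res3}) for $d=4$.

\medskip
The lower bounds in Eq.(\ref{res3}) are obtained for all $d\ge3$ at once, by reversing
single steps. We use the renewal equation for first encounters, as in
\cite{bmb,mobc}. Let $f(u)$ and $g(u)$ be the $\nu$-measures of the traps which meet $X$
at time $u$ for the first and for the last time, respectively. Both lie in $[0,1]$,
and both sum to $\mu$. Define the matrix $M(u,s)=p_{s-u}(X_s-X_u)$ for $u<s$, with zero
entries otherwise. Decomposing at the first or last meeting shows that all components
of $f^{\top}(1+M)$ and of $(1+M)g$ equal one. Decomposing at the next meeting shows
that $1-(1+M)^{-1}$ is the matrix of first return probabilities, whose entries lie
between $0$ and those of $M$. For a second path, marked by primes, it follows that
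\begin{equation}
  \mu'-\mu=-f^{\top}(M'-M)g',\qquad
  (f'-f)^{\top}=-f^{\top}(M'-M)(1+M')^{-1}. \label{resolv}
\end{equation}

Let $\xi_j=X_j-X_{j-1}$. Let $\nabla_j$ denote the change of a quantity when $\xi_j$ is
replaced by $-\xi_j$ and all other steps are kept. Then $\nabla_jM(u,s)$ vanishes
unless $u<j\le s$. With $r=s-u$, Eq.(\ref{grad}) gives
\[
 |\nabla_jM|\le C\min\big(\sqrt r,\,1+|X_s-X_u|\big)\,r^{-1-d/2},\qquad
 |\nabla_i\nabla_jM|\le Cr^{-1-d/2}\quad(i\ne j).
\]
Since $g(s)$ depends only on the steps after $s$, Eq.(\ref{resolv}) becomes
\begin{equation}
  \nabla_j\mu=-\sum_{u<j\le s}f(u)\,\nabla_jM(u,s)\,g(s). \label{dmu}
\end{equation}
The upper bounds already proven give $\av{|X_s-X_u|}\le Cr^{1/4}$ in $d=3$, and
$\av{|X_s-X_u|}\le r^{1/2}$ in $d\ge4$. There are at most $r$ terms for each $r$, so
$\av{|\nabla_j\mu|}\le C$.

Next let $i<j$. The component $v$ of $f^{\top}\nabla_iM$ vanishes for $v<i$, and its
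modulus is at most $C(v-i+1)^{-(d-1)/2}$ otherwise. Convolution with $C(1+r)^{-d/2}$
preserves this bound, so by Eq.(\ref{resolv}) it also holds for $\nabla_if(v)$.
Applying $\nabla_i$ to Eq.(\ref{dmu}) now gives, for every path,
\begin{equation}
 |\nabla_i\nabla_j\mu|\le C\sum_{u<i,\ s\ge j}(s-u)^{-1-d/2}
  +C\sum_{i\le u<j}\big[(u-i+1)(j-u)\big]^{-(d-1)/2}\le C(j-i)^{1-d/2}. \label{ddmu}
\end{equation}

We finish with a discrete form of the Cram\'er-Rao inequality. Put
$\pi_j=1/(1+e^{c\nabla_j\mu})$ and $S_j=\pi_j\xi_j$. Pairing each path with the one in
which $\xi_j$ is reversed shows that, for any vector valued function $\Phi$ of the path,
\[
  \av{S_j\cdot\Phi}=-\av{\pi_j(1-\pi_j)\,\xi_j\cdot\nabla_j\Phi}.
\]
For $\Phi=X_{u+n}-X_u$ and $u<j\le u+n$ the right hand side is
$2\av{\pi_j(1-\pi_j)}\ge\frac12\exp(-c\av{|\nabla_j\mu|})\ge\delta$. For $\Phi=S_i$,
$i\ne j$, its modulus is at most $C|i-j|^{1-d/2}$ by Eq.(\ref{ddmu}). Hence
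$S=S_{u+1}+\dots+S_{u+n}$ satisfies $\av{S\cdot(X_{u+n}-X_u)}\ge\delta n$ and
$\av{S^2}\le CnG_d(n)$. The Schwarz inequality gives $V(u,u+n)\ge\delta n/G_d(n)$,
which completes the proof of Eq.(\ref{res3}).

\medskip
It remains to discuss the survival probability for $d\ge3$. Put $a(n)=-\ln P_A(n-1)$.
Split a path into the parts before time $n$ and from time $n$ on. Then
$\mu=\mu_1+\mu_2-\Omega$, where $\mu_1$ and $\mu_2$ refer to the two parts and
\[
   \Omega=\sum_{u<n\le s}f(u)M(u,s)g(s)\ge0
\]
is the measure of the traps which meet both. Hence $a$ is subadditive, and
$\lambda_d=\lim a(n)/n$ exists. The column sums of $1+M$ are bounded, so the renewal
equation gives $\mu\ge\delta n$ for any path with $n$ points. Thus $\lambda_d>0$.

For two parts of equal length we have $2a(n)-a(2n)=\ln\av{e^{c\Omega}}'$. Here the prime
means that the parts are independent, each conditioned on its own survival, and are
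joined by one free step. Since $f,g\le1$, we have $\Omega\le CG_d(n)$.

For a lower bound, take a time interval with $\ell$ points. The traps which meet $X$ in
it have measure at least $\delta\ell$. Those among them which have also met $X$ before
it have measure at most $C\sum_r\min(r,\ell)r^{-d/2}\le C\sqrt\ell$. So for large $\ell$
the sum of $f$ over the interval is at least $\delta\ell$, and the same holds for $g$.
Now consider the terms of $\Omega$ with $n-2\ell\le u<n-\ell$ and
$n+\ell\le s<n+2\ell$. By Eq.(\ref{gauss}), with probability at least $1/2$ all of them
have $|X_s-X_u|\le C\sqrt\ell$, and thus $M(u,s)\ge\delta\ell^{-d/2}$. They contribute
at least $\delta\ell^{2-d/2}$ to $\av{\Omega}'$. Summing over powers of two with
$C\le\ell\le n/2$ and using Jensen's inequality, we get $2a(n)-a(2n)\asymp G_d(n)$ for
large $n$. Eq.(\ref{res4}) then follows from the telescoping sum
\[
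  a(n)-\lambda_dn=\sum_{j\ge0}2^{-j-1}\big[2a(2^jn)-a(2^{j+1}n)\big].
\]

\medskip
To summarize, the survivors of the trapping reaction are subdiffusive in all dimensions
up to four, although the form of the decay law changes already at $d=2$. At late times
$\av{R_A^2}$ is much smaller in $d=2$ than in either $d=1$ or $d=3$. The slow growth and
the ordering in $d$ found in \cite{mg} are therefore no evidence of a transient. The
drift of $-t^{-1}\ln P_A(t)$ in $d=3$ is a transient, and it decays like $t^{-1/2}$.

For the present model we have established the exponent $1/3$ conjectured in
\cite{ads1}, while the diffusive behaviour conjectured in \cite{ads2} fails in $d=3$
and $4$. Both conjectures were stated for continuous time, and we have not carried out
the proofs in that setting. We have also not determined the power of the logarithm in
$d=2$, or any limit law. In $d=1$ the growth of $\av{R_A^2}$ itself remains open within
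the bounds of Eq.(\ref{res1}). The lower bound there has the exponent predicted in
\cite{abb}.

\begin{thebibliography}{99}
\bibitem{smoluch} M.V. Smoluchowski, Phys. Z. {\bf 17}, 557, 585 (1916).
\bibitem{dv} M. Donsker and S.R.S. Varadhan, Commun. Pure Appl. Math. {\bf 28}, 525
  (1975); {\bf 32}, 721 (1979).
\bibitem{sznitman} A.-S. Sznitman, {\it Brownian Motion, Obstacles and Random Media}
  (Springer, Berlin 1998).
\bibitem{bl} M. Bramson and J.L. Lebowitz, Phys. Rev. Lett. {\bf 61}, 2397 (1988).
\bibitem{bb} A.J. Bray and R.A. Blythe, Phys. Rev. Lett. {\bf 89}, 150601 (2002).
\bibitem{bmb} A.J. Bray, S.N. Majumdar, and R.A. Blythe, Phys. Rev. E {\bf 67}, 060102
  (2003).
\bibitem{mobc} M. Moreau, G. Oshanin, O. B\'enichou, and M. Coppey, Phys. Rev. E
  {\bf 67}, 045104 (2003); {\bf 69}, 046101 (2004).
\bibitem{dgrs} A. Drewitz, J. G\"artner, A.F. Ram\'{\i}rez, and R. Sun, Springer Proc.
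  Math. {\bf 11}, 119 (2012); arXiv:1010.3958.
\bibitem{mg} V. Mehra and P. Grassberger, Phys. Rev. E {\bf 65}, 050101 (2002);
  cond-mat/0111124.
\bibitem{abb} L. Anton, R.A. Blythe, and A.J. Bray, cond-mat/0408584 (2004).
\bibitem{ads1} S. Athreya, A. Drewitz, and R. Sun, Math. Phys. Anal. Geom. {\bf 20}, 1
  (2017); arXiv:1603.01709.
\bibitem{oz} M. \"Oz, ALEA Lat. Am. J. Probab. Math. Stat. {\bf 16}, 33 (2019).
\bibitem{ads2} S. Athreya, A. Drewitz, and R. Sun, arXiv:2401.10179 (2024).
\bibitem{garban} C. Garban, arXiv:2312.04536 (2023).
\bibitem{cdl} L. Coquille, P. Dario, and A. Le Ny, arXiv:2412.15782 (2024).
\bibitem{wolff} U. Wolff, Phys. Rev. Lett. {\bf 62}, 361 (1989).
\bibitem{cp} O. Cohen-Alloro and R. Peled, arXiv:1711.00259 (2017).
\bibitem{griffiths} R.B. Griffiths, J. Math. Phys. {\bf 8}, 478 (1967); D.G. Kelly and
  S. Sherman, J. Math. Phys. {\bf 9}, 466 (1968).
\bibitem{ll} G.F. Lawler and V. Limic, {\it Random Walk: A Modern Introduction}
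  (Cambridge University Press, Cambridge 2010).
\bibitem{harris} T.E. Harris, Proc. Cambridge Philos. Soc. {\bf 56}, 13 (1960).
\bibitem{de} A. Dvoretzky and P. Erd\H{o}s, in {\it Proc. Second Berkeley Symposium on
  Mathematical Statistics and Probability}, p. 353 (1951).
\end{thebibliography}
\end{document}
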